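# Soliton decay and radiation in random birefringent optical fibers: the long distance limit of the Manakov PMD equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We identify the limit of the Manakov PMD equation, with anomalous dispersion, over distances much longer than the dispersion and nonlinear lengths. This regime was left open by de Bouard and Gazeau. Both linear and nonlinear polarization mode dispersion are kept. For an open and dense set of initial data in $L^1\cap H^1$, of any size, the field resolves into solitons and radiation, and the limit is deterministic. Each soliton keeps its velocity and its amplitude obeys an explicit differential equation. No soliton is created, and the radiation solves an explicit kinetic equation. In particular, we prove the square root law of soliton broadening predicted in the optics literature.

## 1. Introduction

Wai and Menyuk [19] derived the Manakov PMD equation to describe light in a fiber whose birefringence varies at random (PMD stands for polarization mode dispersion). De Bouard and Gazeau [5] proved that it is globally well posed. They also proved that it converges to a stochastic PDE when the fiber length $l$ is comparable to the dispersion length $l_d$ and the nonlinear length $l_{nl}$. They singled out the regime $l\gg l_d\sim l_{nl}$ as physically relevant and left it open. This is the regime of soliton transmission: PMD is weak over one soliton period, and its effect accumulates over many periods. The purpose of the present paper is to find the limit in this regime.

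Formal perturbation theory predicts that a soliton sheds radiation and that its width grows like the square root of the distance [3, 13, 17]. For the scalar Schrödinger equation in a random medium, Garnier [6] derived laws of this kind from inverse scattering and an adiabatic approximation.

The obstacle to a proof is that the emitted radiation carries a mass of order one. The solution leaves every small $H^1$ neighbourhood of the solitons. Since the equation is focusing, one must also exclude that the radiation gathers into new solitons. The rigorous results on solitons under weak noise that are closest to our problem concern the KdV equation, and they need the remainder to stay small in the energy space [4, 10, 20]. The averaging theorem of Kuksin and Piatnitski [12] treats a damped equation on the circle, where nothing is radiated.

We apply the perturbed test function method [5, 18] to the transmission coefficient of the Lax operator of Manakov [15]. The use of this coefficient and of its local densities as functionals on Sobolev spaces comes from [8, 11]. To compute the averaged dynamics we use profile decompositions [7, 9] and a rigidity theorem, in the spirit of Martel and Merle [16].

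### 1.1. Presentation of the model

Let $\sigma_1,\sigma_2,\sigma_3$ be the Pauli matrices, and set $\sigma_m=\sum_km_k\sigma_k$ for $m\in\mathbb S^2$. For anomalous dispersion, after rescaling $x$ and $X$, equation (1.9) of [5] reads

$$i\partial_tX+\partial_x^2X+2|X|^2X+i\beta\sigma_{m(t)}\partial_xX+\tfrac38\Big[(X^*\sigma_{m(t)}X)\sigma_{m(t)}-\tfrac13|X|^2\Big]X=0. \tag{1.1}$$

Here $X(t,x)\in\mathbb C^2$, $t$ is the distance along the fiber and $x$ is the retarded time. The first three terms form the Manakov equation. The last two are the linear PMD, of strength $\beta\ge0$, and the nonlinear PMD.

In [5], $m$ is a function of a diffusion on $\mathbb S^3$. Itô's formula shows that $m$ is itself a Brownian motion on $\mathbb S^2$. We write its generator as $\Delta_m/(2\ell)$, so that $\ell$ is the correlation length in units of $l_d$. The starting point $m(0)$ is arbitrary. By [5, Theorem 1.1], each $X_0\in H^1$ gives a unique adapted solution in $C(\mathbb R_+;H^1)$, and its $L^2$ norm is constant.

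The limit studied in [5] is $\ell\to0$ with $\beta^2\ell$ and $t$ of order one. The long distance regime is

$$\gamma:=\ell(1+\beta^2)\to0,\qquad \frac{\beta^2}{1+\beta^2}\to\alpha\in[0,1],\qquad t=\frac\tau\gamma . \tag{1.2}$$

No other relation between $\beta$ and $\ell$ is assumed. We write $X_\tau=X(\tau/\gamma)$.

The results are stated in Section 1.2. Section 2 collects the properties of the transmission coefficient. Section 3 contains the uniform bounds and the averaging argument. Section 4 describes the field at typical distances. The two theorems are proved in Sections 5 and 6, and the technical lemmas in Section 7.

### 1.2. Notation and main results

Function spaces consist of $\mathbb C^2$-valued functions on $\mathbb R$, and $\|\cdot\|_p$ is the $L^p$ norm. We set

$$M(u)=\int|u|^2,\qquad P(u)=\operatorname{Im}\int u^*u',\qquad H(u)=\int|u'|^2-|u|^4 .$$

Points of the upper half-plane $\mathbb C_+$ are written $z=k+i\kappa$ or $\zeta=\xi+i\eta$. For a finite measure $\mu$ on $\mathbb R$, put

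$$Q_\zeta(x)=\eta\operatorname{sech}(\eta x)e^{i\xi x},\qquad B_\zeta(z)=\frac{z-\zeta}{z-\bar\zeta},\qquad \mathcal C[\mu](z)=i\int\frac{\mu(dp)}{p-z}.$$

A *soliton* is a function $Q_\zeta(\cdot-x_0)e$ with $e\in\mathbb C^2$ and $|e|=1$. Under the Manakov flow it travels at velocity $2\xi$.

For $u\in H^1$ and $z\in\mathbb C_+$, let $\psi=(\psi_0,\psi_1)\in\mathbb C\times\mathbb C^2$ solve

$$\psi_0'=-u^*\psi_1,\qquad \psi_1'=iz\psi_1+u\psi_0,\qquad \psi(-\infty)=(1,0). \tag{1.3}$$

The (inverse) transmission coefficient is $a(z;u)=\psi_0(+\infty)$. As recalled in Section 2, it has a unique factorization with $\mu\ge0$:

$$a(\cdot\,;u)=e^{\mathcal C[\mu]}\prod_jB_{\zeta_j},\qquad M(u)=\mu(\mathbb R)+2\sum_j\eta_j. \tag{1.4}$$

The zeros $\zeta_j$ describe the solitons contained in $u$, and $\mu$ is the spectrum of its radiation.

We call $X_0\in H^1$ **admissible** if $a(\cdot\,;X_0)$ has finitely many zeros $\zeta_1,\dots,\zeta_N$ ($N\ge0$), these zeros are simple with distinct real parts, and the measure $\mu_0$ in (1.4) has a bounded density. Solitons are admissible. Admissible data form an open and dense subset of $L^1\cap H^1$ (Section 7).

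For such a datum, define $\zeta_j(\tau)=\xi_j+i\eta_j(\tau)$ by $\zeta_j(0)=\zeta_j$ and

$$\frac{d\eta_j}{d\tau}=-g(\eta_j),\qquad g(\eta)=\frac{4\alpha}9\,\eta^3+\frac{1-\alpha}{450}\,\eta^5. \tag{1.5}$$

With $q=p-\xi$, the emission spectrum of a soliton is

$$\Lambda_\zeta(p)=\pi(q^2+\eta^2)\operatorname{sech}^2\Big(\frac{\pi q}{2\eta}\Big)\Big[\frac\alpha6+\frac{(1-\alpha)(3\eta^2+11q^2)}{11520}\Big]. \tag{1.6}$$

Finally, set

$$\mu_\tau=\mu_0+\sum_j\int_0^\tau\Lambda_{\zeta_j(s)}\,ds,\qquad \bar a_\tau=e^{\mathcal C[\mu_\tau]}\prod_{j=1}^NB_{\zeta_j(\tau)} .$$

**Theorem 1.1.** *Let $X_0$ be admissible and let $T,\kappa>0$. In the limit (1.2),*

$$\sup_{\tau\le T}\ \sup_{\operatorname{Im}z\ge\kappa}|a(z;X_\tau)-\bar a_\tau(z)|\to0\quad\text{in probability.}$$

*In particular, the $N$ zeros follow (1.5) uniformly on $[0,T]$, and the imaginary parts of all other zeros tend uniformly to zero.*

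To describe the field itself, let $f_\tau(dy,dp)$ be the solution of the kinetic equation

$$\partial_\tau f+2p\,\partial_yf=\sum_j\Lambda_{\zeta_j(\tau)}(p)\,\delta_{2\xi_j\tau}(y),\qquad f_0=\delta_0\otimes\mu_0. \tag{1.7}$$

The distribution of a function $r$ in the variables $y=\gamma x$ and frequency $p$ is given by its Husimi measure

$$\mathcal W[r]=\frac1{2\pi\gamma}\Big|\int r(x)\,(\gamma/\pi)^{1/4}e^{-\gamma(x-y/\gamma)^2/2}e^{-ipx}dx\Big|^2dy\,dp .$$

Consider the decompositions

$$u=\sum_{j=1}^NQ_{\zeta_j(\tau)}(\cdot-x_j)\,e_j+r,\qquad x_j\in\mathbb R,\quad |e_j|=1. \tag{1.8}$$

With $d$ the bounded Lipschitz distance, let $\mathcal D(\tau,u)$ be the infimum over these decompositions of

$$\|r\|_\infty+\sum_j|\gamma x_j-2\xi_j\tau|+d(\mathcal W[r],f_\tau).$$

**Theorem 1.2.** *Let $X_0$ be admissible and let $0<\tau_0<T$. In the limit (1.2),*

$$\sup_{\tau_0\le\tau\le T}\mathcal D(\tau,X_\tau)\to0\quad\text{in probability.}$$

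*If $X_0$ is a soliton, one may take $\tau_0=0$.*

In the original variable, (1.5) reads $d\eta/dt=-\frac49\beta^2\ell\,\eta^3-\frac{1}{450}\ell\,\eta^5$. When linear PMD dominates, this gives the square root law

$$\eta(t)=\eta(0)\big(1+\tfrac89\beta^2\ell\,\eta(0)^2t\big)^{-1/2}.$$

The nonlinear PMD vanishes in the limit of [5], but it survives here when $\beta$ stays bounded.

The proof rests on three points.

1. At most distances, every concentrated part of the field is a solution of the Manakov equation that does not split.
2. The whole spectrum of such a solution lies on one vertical line.
3. If $a-\bar a_\tau$ is $O(\sqrt\kappa)$ in the Hardy space of $\{\operatorname{Im}z>\kappa\}$, then so are its drift and its diffusion coefficient, with constants independent of $\kappa$. This uniformity is what excludes new solitons.

We do not treat data containing two solitons of equal velocity, such as $(2\operatorname{sech}x,0)$. We do not determine the vectors $e_j$, nor a rate of convergence.

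## 2. The transmission coefficient

Iterating (1.3) gives

$$a(z;u)=\sum_{n\ge0}(-1)^n\int_{y_1<x_1<\dots<y_n<x_n}\ \prod_{i=1}^nu^*(x_i)u(y_i)\,e^{iz(x_i-y_i)}. \tag{2.1}$$

Thus $a$ is invariant under translations and constant unitary matrices. Moreover $a(z;e^{i\xi x}u)=a(z-\xi;u)$ and $a(z;\lambda u(\lambda\cdot))=a(z/\lambda;u)$.

From (1.3), $(|\psi|^2)'=-2\kappa|\psi_1|^2$. Hence $|a|\le|\psi|\le1$ and $\|\psi_1\|_2^2\le1/(2\kappa)$. An integration by parts gives $iz(a-1)=\int u'^*\psi_1+|u|^2\psi_0$, so

$$|z|\,|a(z;u)-1|\le M(u)+\kappa^{-1/2}\|u'\|_2. \tag{2.2}$$

Let $K_zh(x)=\int_{-\infty}^xe^{iz(x-y)}h(y)\,dy$. This operator has norm at most $\kappa^{-1/2}$ from $L^2$ to $L^\infty$ and from $L^1$ to $L^2$. So for $u$ in a ball of $L^2$ and $\kappa\ge\kappa_0$ large, the Riccati equation

$$w=K_z\big(u+(u^*w)w\big) \tag{2.3}$$

is a contraction on $\{w\in L^2:\|w\|_\infty\le1\}$ in both norms, and $\|w\|_\infty\le\frac14$. Its solution is $w=\psi_1/\psi_0$, and $\log a=-\int u^*w$. We fix $\kappa_0$ for the ball of radius $2\|X_0\|_2+1$.

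For $z=i\kappa$ and $\kappa\to\infty$, we have $\kappa w\to u$ in $L^2\cap L^\infty$. Inserting (2.3) in $-\int u^*w$ gives

$$\log a(i\kappa;u)=-\frac{M(u)}\kappa+\frac{iP(u)}{\kappa^2}+\frac{H(u)}{\kappa^3}+o(\kappa^{-3}). \tag{2.4}$$

The canonical factorization of bounded holomorphic functions and the first term of (2.4) yield (1.4).

Let $\Phi_t$ be the Manakov flow. For Schwartz solutions, the Lax pair [1, 15] gives

$$\partial_t\psi=-z\,\partial_x\psi+i\begin{pmatrix}-|u|^2&u'^*\\u'&uu^*\end{pmatrix}\psi .$$

Hence $a$ is conserved, and

$$(\partial_t+2k\partial_x)|\psi|^2=4\kappa\operatorname{Im}(\psi_1^*u\,\psi_0), \tag{2.5}$$

$$\partial_t(u^*w)+\partial_xJ=0,\qquad J=z\,u^*w-i|u|^2+iu'^*w. \tag{2.6}$$

These identities extend to $H^1$ solutions by density.

We write (1.1) as $\partial_tX=(\mathcal H+\beta V_m+Y_m)X$, where $\mathcal H=\mathcal H_0+Y_0$ and

$$\mathcal H_0u=iu'',\quad Y_0u=2i|u|^2u,\quad V_mu=-\sigma_mu',\quad Y_mu=\tfrac{3i}8\big[(u^*\sigma_mu)\sigma_m-\tfrac13|u|^2\big]u .$$

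As functions of $m$, $V_m$ and $Y_m$ are spherical harmonics of degrees 1 and 2. In an eigenbasis of $\sigma_m$, the flow $e^{\theta V_m}$ translates the two components by $\pm\theta$. The flow $e^{\theta Y_m}$ rotates their phases pointwise. Both flows preserve $M$ and $P$.

A vector field $W$ acts on functionals by $WF(u)=DF(u)[Wu]$. With $\mathbb E_m$ the uniform average over $\mathbb S^2$, the averaged generator is

$$\mathcal N=\alpha\,\mathbb E_mV_m^2+\tfrac{1-\alpha}3\,\mathbb E_mY_m^2 .$$

By translation invariance,

$$V_m^2a=D^2a[\sigma_mu',\sigma_mu']-D^2a[u',u']. \tag{2.7}$$

For $\kappa\ge\kappa_0$, and for $\varphi\in C_c^\infty(\mathbb R)$ or $\varphi\equiv1$, define

$$F_\varphi(u)=\int\varphi(\gamma x)\,u^*w\,dx .$$

Then $F_1=-\log a$ and $\mathcal HF_\varphi=\gamma\int\varphi'(\gamma x)J\,dx$.

The next five lemmas are proved in Section 7.

**Lemma 2.1.** *Let $F$ be $F_\varphi$ for a fixed $z$, or $a(z;\cdot)$ with $z$ in a compact subset of $\mathbb C_+$. Let $W,W'\in\{V_m,Y_m,Y_0\}$. On bounded subsets of $H^1\cap\{M\le M(X_0)\}$, uniformly in $m$ and $\gamma\le1$, the gradients of $F$ and $WF$ are bounded in $H^1$ and Lipschitz from $L^2$ to $L^2$. Consequently $W'WF$ is bounded and Lipschitz for the $L^2$ distance.*

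For a function $E$ on $\mathbb C_+$ and a function $h$ on $\mathbb R$, set

$$|\!|\!|E|\!|\!|_\kappa^2=\int|E(k+i\kappa)|^2dk,\qquad \|h\|_*=\inf_{h=h_1+h_2}\big(\|h_1\|_1+\kappa^{-1/2}\|h_2\|_2\big).$$

**Lemma 2.2.** *Let $\|u\|_*\le A$ and $n\ge1$. With a constant $C$ depending only on $A$ and $n$, and not on $\kappa$,*

$$\sup_{\operatorname{Im}z=\kappa}|D^na(u)[h_1,\dots,h_n]|\le C\prod_i\|h_i\|_*,\qquad |\!|\!|D^na(u)[h_1,\dots,h_n]|\!|\!|_\kappa\le C\|h_1\|_2\prod_{i\ge2}\|h_i\|_* .$$

We use the profile decomposition of [7, 9]. A bounded sequence $u_n$ in $H^1$ has a subsequence for which there are profiles $\phi^l$ and points $x_n^l$ with the following properties:

- $|x_n^l-x_n^{l'}|\to\infty$ for $l\ne l'$, and $u_n(\cdot+x_n^l)\rightharpoonup\phi^l$.
- With $r_n^J=u_n-\sum_{l\le J}\phi^l(\cdot-x_n^l)$, the squared $L^2$ and $H^1$ norms decouple as $n\to\infty$.
- $\lim_J\limsup_n\|r_n^J\|_\infty=0$.

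Given $\gamma_n\to0$, we may also assume that $\gamma_nx_n^l\to y^l$ in the circle $\mathbb R\cup\{\infty\}$. We may assume that $\mathcal W[r_n^J]$ converges weakly to a measure $f$ on $(\mathbb R\cup\{\infty\})\times\mathbb R$, as $n\to\infty$ and then $J\to\infty$ along a subsequence. For a measure in $(y,p)$, the symbol $\mathcal C$ refers to its $p$-marginal.

**Lemma 2.3.** *Let $M(u_n)\le M(X_0)$, $W\in\{V_m,Y_m\}$ and $\nu\in\{0,1,2\}$. Then*

$$W^\nu F_\varphi(u_n)\to-\partial_\theta^\nu\Big\{\sum_l\varphi(y^l)\log a(z;e^{\theta W}\phi^l)+\mathcal C[\varphi f]\Big\}\Big|_{\theta=0},$$

*and, locally uniformly on $\mathbb C_+$,*

$$W^\nu a(u_n)\to\partial_\theta^\nu\Big\{e^{\mathcal C[f]}\prod_la(e^{\theta W}\phi^l)\Big\}\Big|_{\theta=0}.$$

*The sum and the product may be differentiated term by term. If the profiles are finitely many solitons with parameters $\zeta_l$, then also*

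$$\gamma_n^{-1}\mathcal HF_\varphi(u_n)\to-\sum_l2\xi_l\,\varphi'(y^l)\log B_{\zeta_l}-\mathcal C[2p\,\varphi'f].$$

**Lemma 2.4.** *At a soliton with parameter $\zeta$, one has $a=B_\zeta$, $V_ma=Y_ma=0$, and*

$$\mathcal Na=B_\zeta\Gamma_\zeta,\qquad \Gamma_\zeta:=-g(\eta)\,\partial_\eta\log B_\zeta+\mathcal C[\Lambda_\zeta].$$

In particular, $\partial_\tau\bar a_\tau=\bar a_\tau\sum_j\Gamma_{\zeta_j(\tau)}$.

**Lemma 2.5.** *Let $\phi\in H^1$.*

*(1) If $H(\phi)\le0$, then $\|\phi'\|_2\le M(\phi)^{3/2}$.*

*(2) Let $\eta$ range in a compact subset of $(0,\infty)$ and let $0\le\delta\le1$. If $2\eta\le M(\phi)\le2\eta+\delta$ and $H(\phi)\le-\frac23\eta^3$, then $\phi$ is within $C\sqrt\delta$ in $H^1$ of a soliton with parameter $i\eta$.*

By (2.4) and part (2) with $\delta=0$, any $\phi$ with $a(\cdot\,;\phi)=B_\zeta$ is a soliton.

## 3. Uniform bounds and the perturbed test function method

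Fix $T$ and $R>\|X_0\|_{H^1}$. Let

$$\tau_R=T\wedge\inf\{\tau:\|X_\tau\|_{H^1}\ge R\},$$

and let $\mathbb Q$ be the restriction of $\mathbb P\otimes d\tau$ to $\{\tau<\tau_R\}$. In this section, $o(1)$ refers to the limit (1.2) with $R$ fixed. Before $\tau_R$ we have

$$\|\partial_tX\|_{H^{-1}}\le C_R(1+\beta). \tag{3.1}$$

Itô's formula is always applied after mollifying $X$ in $x$. All terms in the resulting identities are continuous on $H^1$, so the mollification can be removed.

### 3.1. Comparison with the Manakov flow

We will use the following compactness fact.

**(C)** Let $v_n$ be bounded in $C([0,S];H^1)$, with $v_n(0)\rightharpoonup\phi$. Suppose that $v_n(s)-v_n(0)-\int_0^s\mathcal Hv_n\to0$ in $H^{-2}$, uniformly in $s$. Then $v_n(s)\to\Phi_s\phi$ locally uniformly in $(s,x)$.

This follows from the Arzelà–Ascoli theorem and uniqueness for the Manakov equation in $L^\infty_tH^1$.

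**Lemma 3.1.** *For each $S>0$, $\ \sup_{0\le s\le S}\|X(\tau/\gamma+s)-\Phi_s(X_\tau)\|_\infty\to0$ in $\mathbb Q$-measure.*

*Proof.* The set where $\tau+\gamma S>\tau_R$ has $\mathbb Q$-measure at most $\gamma S$, so we discard it. Put $\widetilde V_m=\beta V_m+\frac13Y_m$. Harmonics of degree $n$ have eigenvalue $-\lambda_n/\ell$, where $\lambda_n=n(n+1)/2$. Itô's formula therefore gives

$$(\beta V_m+Y_m)X\,dt=-\ell\,d(\widetilde V_mX)+\ell\,D\widetilde V_m(X)[\partial_tX]\,dt+d\mathcal M .$$

Here $\mathcal M$ is an $L^2$-valued martingale whose quadratic variation grows at rate at most $C_R\gamma$. By (3.1) and Doob's inequality, the integral of the left side over $[\tau/\gamma,\tau/\gamma+s]$ tends to zero in $H^{-2}$, uniformly for $s\le S$, in $\mathbb Q$-measure.

If the lemma failed, we could choose a sequence of paths for which this integral tends to zero while the difference in the statement stays above a positive constant at some points $(s_n,x_n)$. Translate by $x_n$ and apply (C) to both terms of the difference. They have the same limit, which is a contradiction. ∎

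### 3.2. Uniform bounds

The generator of $(X,m)$ is $\mathcal L=\mathcal H_0+Y_0+Y_m+\beta V_m+\Delta_m/(2\ell)$. To avoid losing derivatives, we build the correctors along the free flow. If $G_m(u)$ is a harmonic of degree $n\ge1$ in $m$, set

$$\mathcal RG_m(u)=\int_0^\infty e^{-\lambda_ns/\ell}\,G_m(e^{is\partial_x^2}u)\,ds .$$

Extend $\mathcal R$ linearly to polynomials in $m$ of mean zero. Then

$$\mathcal L\mathcal RG=-G+(Y_0+Y_m+\beta V_m)\mathcal RG. \tag{3.2}$$

**Proposition 3.2.** $\ \lim_{R\to\infty}\limsup_{\gamma\to0}\mathbb P(\tau_R<T)=0$.

*Proof.* Let $\mathcal E=H+M^3+M+1$. The inequality $\|u\|_\infty^2\le\|u\|_2\|u'\|_2$ gives $\mathcal E\ge1+\frac12\|u\|_{H^1}^2$. We have $\mathcal{LE}=\beta V_mH+Y_mH$, where

$$V_mH=-V_m\int|u|^4,\qquad Y_mH=\mathcal H_0U_m,\qquad U_m=\tfrac3{16}\int\Big[(u^*\sigma_mu)^2-\tfrac13|u|^4\Big].$$

Let $G_j$ denote any integral of a quartic expression in $u,\bar u$ with at most $j$ derivatives and with coefficients polynomial in $m$. Let $\langle G_j\rangle$ denote any finite sum of terms $\int G_j(e^{is\partial_x^2}u)\,\pi(ds)$ with $\int(1+s/\ell)\,|\pi|(ds)\le C$. Then

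$$\mathcal RV_mH=\ell\langle G_1\rangle,\qquad \mathcal RY_mH=\ell\langle G_2\rangle .$$

Integrating by parts in $s$ gives a second expression, $\mathcal RY_mH=\frac3\ell\mathcal RU_m-U_m=\langle G_0\rangle$.

Since $V_m$ commutes with the free flow, $V_m\mathcal RY_mH=\langle G_1\rangle$. This function is odd in $m$, so it has mean zero. We may therefore set

$$\mathcal E^1=\mathcal R(\beta V_mH+Y_mH),\qquad \mathcal E^2=\mathcal R(\beta V_m\mathcal RY_mH)=\beta\ell\langle G_1\rangle .$$

Both are $o(1)$ on the ball $\|u\|_{H^1}\le R$. By (3.2),

$$\mathcal L(\mathcal E+\mathcal E^1+\mathcal E^2)=(Y_0+Y_m)\big(\ell\langle G_2\rangle+\beta\ell\langle G_1\rangle\big)+\beta^2\ell\langle G_2\rangle. \tag{3.3}$$

After an integration by parts, each factor in $G_2$ carries at most one derivative. Hence $|G_2(v)|\le C\|v\|_\infty^2\|v\|_{H^1}^2$ and

$$|DG_2(v)[h]|\le C\|v\|_\infty\|v\|_{H^1}\big(\|v\|_\infty\|h\|_{H^1}+\|h\|_\infty\|v\|_{H^1}\big).$$

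We take $v=e^{is\partial_x^2}u$ and $h=e^{is\partial_x^2}(Y_0+Y_m)u$, and use $\|e^{is\partial_x^2}u-u\|_\infty\le Cs^{1/4}\|u\|_{H^1}$. This bounds (3.3) by

$$\gamma\big[C(1+\|u\|_\infty^4)\,\mathcal E+o(1)\big],$$

with $C$ independent of $R$. Itô's formula for the concave function $\log(\mathcal E+\mathcal E^1+\mathcal E^2)$ then gives

$$\mathbb E\log\mathcal E(X_{\tau_R})\le\log\mathcal E(X_0)+C\int(1+\|X_\tau\|_\infty^4)\,d\mathbb Q+o(1).$$

The $L^2$ theory of the cubic equation [2, Section 4.6], which applies unchanged to the Manakov system, gives the Strichartz bound $\int_0^1\|\Phi_su\|_\infty^4\,ds\le C(M(u))$. Averaging over shifts $s\in[0,1]$ and using Lemma 3.1, we get $\int\|X_\tau\|_\infty^4\,d\mathbb Q\le CT+o(1)$. Therefore $\limsup_{\gamma\to0}\mathbb P(\tau_R<T)\le C/\log(R^2/2)$ for large $R$. ∎

### 3.3. Averaging

**Proposition 3.3.** *Let $F$ be $F_\varphi$, or $a(\cdot+i\kappa;u)$ regarded as an element of $L^2(-\rho,\rho)$. For $\tau\le\tau_R$,*

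$$F(X_\tau)=F(X_0)+\int_0^\tau(\gamma^{-1}\mathcal H+\mathcal N)F(X_s)\,ds+\mathcal M_\tau+\varepsilon_\tau .$$

*Here $\mathbb E\sup_{\tau\le\tau_R}|\varepsilon_\tau|\to0$, and $\mathcal M$ is a continuous martingale with*

$$\frac{d\langle\mathcal M\rangle_\tau}{d\tau}\le C\sup_m\big(|V_mF|+|Y_mF|\big)^2(X_\tau)+o(1),$$

*where $C$ is an absolute constant.*

*Proof.* Let $F^1=\mathcal R(\beta V_mF+Y_mF)$, which is $O(\gamma)$. By (3.2),

$$\mathcal L(F+F^1)=\mathcal HF+(Y_0+Y_m+\beta V_m)F^1 .$$

The martingale part of $F+F^1$ has diffusion coefficient $\ell^{-1/2}\nabla_mF^1$. The stated bound follows from Lemma 2.1 and the equivalence of norms on harmonics of degree at most 2.

Lemma 2.1 and the bound $\|e^{is\partial_x^2}h-h\|_{H^{j-1}}\le Cs^{1/2}\|h\|_{H^j}$, for $j=0,1$, allow us to remove the free flow from the drift:

$$\gamma^{-1}(Y_0+Y_m+\beta V_m)F^1=G_m+o(1),\qquad G_m=\frac\ell\gamma(Y_0+Y_m+\beta V_m)\big(\beta V_m+\tfrac13Y_m\big)F .$$

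The function $G_m$ is a polynomial in $m$ of degree at most 4. Its coefficients are bounded and $L^2$-Lipschitz, uniformly in $\gamma$. Terms odd in $m$ have mean zero, and so does $Y_0Y_mF$. Hence $\mathbb E_mG_m=\mathcal NF+o(1)$.

It remains to replace $G_m$ by its mean. Cut the $t$-axis into blocks of length $n\ell$, with $n$ fixed. By (3.1) and interpolation, $X$ varies by $o(1)$ in $L^2$ on each block, so we may freeze it at the beginning of the block. Conditionally on the past, the average over a block of a mean zero harmonic of $m(t)$ has second moment $O(1/n)$. Thus

$$\limsup_{\gamma\to0}\ \mathbb E\sup_{\tau\le\tau_R}\Big|\int_0^\tau(G_m-\mathbb E_mG_m)\,ds\Big|\le C_R\,n^{-1/2}.$$

Letting $n\to\infty$ ends the proof. ∎

## 4. The field at typical distances

We call $\phi\in H^1$ **non-splitting** if

$$\liminf_{L\to\infty}\iint_{|x-x'|>L}|\Phi_{L^2}\phi(x)|^2\,|\Phi_{L^2}\phi(x')|^2\,dx\,dx'=0 .$$

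**Proposition 4.1.** *Let $\phi\neq0$ be non-splitting. There is $\xi\in\mathbb R$ such that all zeros of $a(\cdot\,;\phi)$ have the form $\xi+i\eta_j$, and the measure in (1.4) is a multiple of $\delta_\xi$. Moreover,*

$$H(e^{-i\xi x}\phi)=-\tfrac23\sum_j\eta_j^3 .$$

*Proof.* By definition, there are $L_i\to\infty$ and points $x_i$ such that, at time $t_i=L_i^2$, the mass of $\Phi_{t_i}\phi$ outside $[x_i-L_i,x_i+L_i]$ tends to zero.

Fix $z$ with $a(z)\ne0$, and let $A=-\log|a(z)|$, which is positive by (1.4). The function $\Theta(t,x)=-\log|\psi|$ increases in $x$ from $0$ to $A$, and $\partial_x\Theta=\kappa|\psi_1|^2/|\psi|^2$. By (2.5),

$$|(\partial_t+2k\partial_x)\Theta|\le2\sqrt\kappa\,|\Phi_t\phi|\,\sqrt{\partial_x\Theta}.$$

The Cauchy–Schwarz inequality gives

$$\int|\Theta(t,x+2kt)-\Theta(0,x)|\,dx\le2t\sqrt{\kappa M(\phi)A}. \tag{4.1}$$

We have $|\psi|\ge|a|$ and $|\psi_1|\le K_{i\kappa}|\Phi_t\phi|$. So the integral of $\partial_x\Theta(t_i,\cdot)$ outside $[x_i-2L_i,x_i+2L_i]$ tends to zero. The same holds for $\partial_x\Theta(0,\cdot)$ outside $[-2L_i,2L_i]$.

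At time $t_i$, the integrand in (4.1) is therefore at least $A-o(1)$ between $0$ and $x_i-2kt_i$, except within distance $2L_i$ of these two points. Hence

$$(A-o(1))\big(|x_i-2kt_i|-4L_i\big)\le2t_i\sqrt{\kappa M(\phi)A}.$$

In particular $x_i/t_i$ is bounded. Let $2\xi$ be a limit point of this sequence. For every $z$ with $a(z)\ne0$ we obtain

$$(k-\xi)^2\log\frac1{|a(z;\phi)|}\le\kappa M(\phi). \tag{4.2}$$

Letting $z$ tend to a zero of $a$ shows that this zero has real part $\xi$. Next, $-\log|a|$ dominates $\int\kappa\,|p-z|^{-2}\mu(dp)$. Integrating (4.2) in $k$ over a compact interval not containing $\xi$, and letting $\kappa\to0$, shows that $\mu$ is supported at $\xi$. Thus, for large $\kappa$,

$$\log a(i\kappa;e^{-i\xi x}\phi)=\sum_j\log\frac{\kappa-\eta_j}{\kappa+\eta_j}-\frac{\mu(\mathbb R)}\kappa .$$

Comparison with (2.4) gives the energy. ∎

**Proposition 4.2.** *Let $\gamma_n\to0$ as in (1.2), and let $\mathcal B_n\subset\{\tau<\tau_R\}$ be measurable sets with $\mathbb Q(\mathcal B_n)\ge\delta>0$. Along a subsequence, there are $(\omega_n,\tau_n)\in\mathcal B_n$ such that every weak limit point of translates of $u_n=X_{\tau_n}(\omega_n)$ is non-splitting.*

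*Proof.* Put

$$\Psi_L(u)=\iint_{|x-x'|\le L}|u(x)|^2|u(x')|^2\,dx\,dx',\qquad p_n(L)=\int\Psi_L(X_\tau)\,d\mathbb Q .$$

Along a subsequence, $p_n(L)\to p(L)$ for all integers $L$. The function $p$ is nondecreasing and bounded. Choose increasing integers $L_i$, $i\ge1$, with $p(\infty)-p(L_i)\le\frac\delta2\,4^{-i}$.

Fix $I$, and discard the set where $\tau+\gamma_nL_I^2\ge\tau_R$. For $i\le I$, consider the set where

$$(\Psi_{L_{I+1}}-\Psi_{L_i})\big(X(\tau/\gamma_n+L_i^2)\big)>2^{-i}.$$

By a shift in $\tau$ and Markov's inequality, its measure is at most $2^i(p_n(L_{I+1})-p_n(L_i))$. The union of these sets has measure at most $\delta/2+o(1)$.

So for some large $n=n(I)$, there is a point of $\mathcal B_n$ outside all of them. We may also require that, at this point, the supremum in Lemma 3.1 with $S=L_I^2$ be less than $1/I$.

Along this sequence, suppose that $u_n(\cdot+x_n)\rightharpoonup\phi$. By (C), for each $i$, the functions $X(\tau_n/\gamma_n+L_i^2,\cdot+x_n)$ converge locally uniformly to $\Phi_{L_i^2}\phi$. By Fatou's lemma, the double integral in the definition of non-splitting is at most $2^{-i}$ for $L=L_i$. ∎

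## 5. Limit of the spectrum: Proof of Theorem 1.1

The proof has two steps. We first estimate the drift and the diffusion coefficient of $a-\bar a_\tau$ at height $\kappa$, uniformly in $\kappa$. We then iterate an exit time estimate over all heights.

By (2.2) and the definition of $\bar a_\tau$, the bounded holomorphic function $E=a(u)-\bar a_\tau$ is $O(1/|k|)$ on each horizontal line. This holds uniformly for $\tau\le T$ and $\|u\|_{H^1}\le R$. So $E$ belongs to the Hardy space of each half-plane $\{\operatorname{Im}z>\kappa\}$. In particular, $|\!|\!|E|\!|\!|_\kappa$ decreases with $\kappa$, and

$$|E(z)|\le(\operatorname{Im}z-\kappa)^{-1/2}\,|\!|\!|E|\!|\!|_\kappa\qquad(\operatorname{Im}z>\kappa). \tag{5.1}$$

Let $|\!|\!|\cdot|\!|\!|_{\kappa,\rho}$ be the same norm restricted to $|k|\le\rho$, and set

$$Z(\tau,u)=|\!|\!|\mathcal Na(u)-\partial_\tau\bar a_\tau|\!|\!|_{\kappa,\rho}+\sup_m\big(|\!|\!|V_ma(u)|\!|\!|_{\kappa,\rho}+|\!|\!|Y_ma(u)|\!|\!|_{\kappa,\rho}\big).$$

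### 5.1. The estimate at height $\kappa$

**Proposition 5.1.** *There are $c,C,\kappa_1>0$, depending only on $X_0$ and $T$, with the following property. Let $\kappa\le\kappa_1$, $\rho<\infty$ and $\tau_n\le T$. Let $u_n$ be bounded in $H^1$, with mass $M(X_0)$, and suppose that all weak limit points of translates of $u_n$ are non-splitting. If $|\!|\!|a(u_n)-\bar a_{\tau_n}|\!|\!|_\kappa\le c\sqrt\kappa$ for all $n$, then*

$$\limsup_nZ(\tau_n,u_n)\le C\sqrt\kappa .$$

*Proof.* Pass to a subsequence with $\tau_n\to\tau$ and with a profile decomposition. Write $\zeta_j=\zeta_j(\tau)$. By Lemma 2.3,

$$a(u_n)\to a_\infty=e^{\mathcal C[f]}\prod_la(\phi^l),$$

and $|\!|\!|a_\infty-\bar a_\tau|\!|\!|_\kappa\le c\sqrt\kappa$ by Fatou's lemma.

*Zeros of $a_\infty$.* The density of $\mu_\tau$ is bounded uniformly for $\tau\le T$. Hence, on $\mathbb C_+$,

$$|\bar a_\tau(z)|\ge c_1\min\big(1,\min_j|z-\zeta_j|\big).$$

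Let $d\le1$ be a positive lower bound for all $\eta_j(T)$ and all $|\xi_i-\xi_j|$ with $i\neq j$. Take $c=c_1d/8$, and take $\kappa_1$ small compared with $d$.

By (5.1), $|a_\infty-\bar a_\tau|\le c$ for $\operatorname{Im}z\ge2\kappa$. So $|a_\infty|\ge c$ in this half-plane outside the discs $|z-\zeta_j|<d/4$. By Rouché's theorem, each disc contains exactly one zero $\zeta_j'$ of $a_\infty$. Applying (5.1) at $\zeta_j'$ gives $|\zeta_j'-\zeta_j|\le C\sqrt\kappa$. The real parts of the $\zeta_j'$ are distinct.

*Classification of the profiles.* Let $\phi\ne0$ be a profile, and let $\xi$ be given by Proposition 4.1. Since $|a(\phi)|\ge|a_\infty|$, evaluation at $\xi+2i\kappa$ gives

$$\log\frac1c\ \ge\ -\log|a(\xi+2i\kappa;\phi)|\ \ge\ \frac1{2\kappa}\Big(\mu(\mathbb R)+2\sum_{\eta_i<2\kappa}\eta_i\Big),$$

where $\mu$ and the $\eta_i$ are those of $\phi$. Each $\zeta_j'$ is a zero of exactly one profile. By Proposition 4.1, no profile has two of them. So there are two kinds of profiles.

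(a) There are $N$ *large* profiles, which we label $\phi^1,\dots,\phi^N$. The mass of $\phi^j$ lies in $[2\eta_j',2\eta_j'+C\kappa]$, and $H(e^{-i\xi_j'x}\phi^j)\le-\frac23\eta_j'^3$. By Lemma 2.5(2), after a translation,

$$\|\phi^j-Q_{\zeta_j}e_j\|_{H^1}\le C\sqrt\kappa .$$

(b) Every other profile is *small*. Its mass $M_l$ is at most $C\kappa$. By Lemma 2.5(1), $v=e^{-i\xi x}\phi^l$ satisfies $\|v'\|_2\le M_l^{3/2}$, and hence $\|v\|_\infty\le M_l$.

*Contribution of a small profile.* Let $W\in\{V_m,Y_m\}$. Multiplication by $e^{i\xi x}$ commutes with $e^{\theta Y_m}$, and it commutes with $e^{\theta V_m}$ up to a constant unitary matrix. Therefore $W^\nu a(z;\phi^l)=W^\nu a(z-\xi;v)$.

We have $\|v\|_*\le C$. The $L^2$ norms of $v'$, $Y_mv$ and $DY_m(v)Y_mv$ are at most $CM_l^{3/2}\le CM_l\sqrt\kappa$. Lemma 2.2 and (2.7) give

$$|\!|\!|Wa(\phi^l)|\!|\!|_\kappa+|\!|\!|W^2a(\phi^l)|\!|\!|_\kappa\le CM_l\sqrt\kappa,\qquad \sup_{\operatorname{Im}z=\kappa}|Wa(\phi^l)|\le CM_l. \tag{5.2}$$

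*Contribution of a large profile.* Along the segment from $Q_{\zeta_j}e_j$ to $\phi^j$, the functions $u$, $u'$, $Y_mu$ and $DY_m(u)Y_mu$ are bounded in $\|\cdot\|_*$. They vary by $O(\sqrt\kappa)$ in $L^2$. Lemmas 2.2 and 2.4, with (2.7), give

$$|\!|\!|a(\phi^j)-B_{\zeta_j}|\!|\!|_\kappa+|\!|\!|Wa(\phi^j)|\!|\!|_\kappa+|\!|\!|\mathcal Na(\phi^j)-B_{\zeta_j}\Gamma_{\zeta_j}|\!|\!|_\kappa\le C\sqrt\kappa, \tag{5.3}$$

and $\sup_{\operatorname{Im}z=\kappa}|Wa(\phi^j)|\le C$.

*Summation.* Let $\Pi_l$ be the product defining $a_\infty$ with the factor $l$ removed, and let $\Pi_{ll'}$ be the product with the factors $l$ and $l'$ removed. Both have modulus at most one. By Lemma 2.3,

$$Wa(u_n)\to\sum_l\Pi_l\,Wa(\phi^l),$$

$$W^2a(u_n)\to\sum_l\Pi_l\,W^2a(\phi^l)+\sum_{l\ne l'}\Pi_{ll'}\,Wa(\phi^l)\,Wa(\phi^{l'}).$$

The convergence is uniform in $m$, because these are polynomials in $m$ of bounded degree.

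Since $\sum M_l\le M(X_0)$, the bounds (5.2) and (5.3) show that the limit of $Wa(u_n)$ is $O(\sqrt\kappa)$ in $|\!|\!|\cdot|\!|\!|_\kappa$. They also show that the limit of $\mathcal Na(u_n)$ equals $\sum_{j\le N}\Pi_jB_{\zeta_j}\Gamma_{\zeta_j}$ up to an error of that size. Finally,

$$\sum_{j\le N}\Pi_jB_{\zeta_j}\Gamma_{\zeta_j}-\partial_\tau\bar a_\tau=\sum_{j\le N}\Gamma_{\zeta_j}\Big[\Pi_j\big(B_{\zeta_j}-a(\phi^j)\big)+a_\infty-\bar a_\tau\Big].$$

The functions $\Gamma_{\zeta_j}$ are bounded on the strip $0<\operatorname{Im}z\le\kappa_1$. So this last expression is also $O(\sqrt\kappa)$. ∎

### 5.2. Exit times

Fix $R$, and let $E_\tau=a(X_\tau)-\bar a_\tau$. For $\kappa\le\kappa_1$, define

$$T_\kappa=\inf\{\tau:|\!|\!|E_\tau|\!|\!|_\kappa\ge c\sqrt\kappa\},\qquad \mathsf p(\tau)=\sup_{\kappa\le\kappa_1}\ \limsup_{\gamma\to0}\ \mathbb P(T_\kappa\le\tau\wedge\tau_R).$$

Since $E_0=0$, we have $\mathsf p(0)=0$. We claim that, for $0<h\le1$ and $\tau+h\le T$,

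$$\mathsf p(\tau+h)\le\mathsf p(\tau)+Ch^2. \tag{5.4}$$

Fix $\kappa$. Choose $\rho$ so that, up to $\tau_R$, the region $|k|>\rho$ contributes at most $c\sqrt\kappa/4$ to $|\!|\!|E|\!|\!|_\kappa$.

By Propositions 4.2 and 5.1, the set where $s<T_\kappa$ and $Z(s,X_s)>2C\sqrt\kappa$ has $\mathbb Q$-measure tending to zero. By Lemma 2.1, $Z$ is bounded before $\tau_R$. Let $I=[\tau,\tau+h]\cap[0,T_\kappa\wedge\tau_R]$. Then

$$\mathbb E\int_IZ(s,X_s)^4\,ds\le C\kappa^2h+o(1).$$

Apply Proposition 3.3, in which $\mathcal Ha=0$. By the Hölder and Burkholder–Davis–Gundy inequalities, the drift and martingale parts of the increment of $E$ over $I$ have fourth moments at most $C\kappa^2h^2+o(1)$ in $|\!|\!|\cdot|\!|\!|_{\kappa,\rho}$. The remainder tends to zero in probability. Hence this increment has norm at least $c\sqrt\kappa/2$ with probability at most $Ch^2+o(1)$. The constant $C$ does not depend on $\kappa$.

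Now suppose that $T_{\kappa/16}>\tau\wedge\tau_R$. Up to time $\tau\wedge\tau_R$ we then have

$$|\!|\!|E|\!|\!|_\kappa\le|\!|\!|E|\!|\!|_{\kappa/16}<c\sqrt\kappa/4 .$$

If also $T_\kappa\le(\tau+h)\wedge\tau_R$, then $I=[\tau,T_\kappa]$. By the choice of $\rho$, the increment of $E$ over $I$ has norm at least $c\sqrt\kappa/2$. This proves (5.4).

Summing (5.4) over $T/h$ steps and letting $h\to0$ gives $\mathsf p(T)=0$. So for every $\kappa'\le\kappa_1$, with probability tending to one, $|\!|\!|E_\tau|\!|\!|_{\kappa'}<c\sqrt{\kappa'}$ for all $\tau\le\tau_R$. By (5.1), on this event,

$$\sup_{\operatorname{Im}z\ge\kappa}|E_\tau(z)|\le c\sqrt{\kappa'/(\kappa-\kappa')}\qquad(\kappa>\kappa').$$

Let $\kappa'\to0$, and then let $R\to\infty$ using Proposition 3.2. The assertion on the zeros follows from Rouché's theorem. Theorem 1.1 is proved. ∎

## 6. Limit of the field: Proof of Theorem 1.2

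By Proposition 3.2, we may fix $R$ and work on the event $\{\tau_R=T\}$. We write $B_j=B_{\zeta_j(\tau)}$ and $\Gamma_j=\Gamma_{\zeta_j(\tau)}$.

**Step 1: resolution at most distances.** Let $\delta(\tau,u)$ be the infimum, over the decompositions (1.8), of

$$\|r\|_\infty+\sum_{i\ne j}(1+|x_i-x_j|)^{-1}.$$

We claim that $\delta(\tau,X_\tau)\to0$ in $\mathbb Q$-measure.

Otherwise, Theorem 1.1 and Proposition 4.2 give $\tau_n\to\tau$ and a sequence $u_n$ with non-splitting profiles, such that $a(u_n)\to\bar a_\tau$ and $\delta(\tau_n,u_n)$ is bounded below. By Lemma 2.3, $\bar a_\tau=e^{\mathcal C[f]}\prod_la(\phi^l)$.

The measure $\mu_\tau$ has no atom, and the numbers $\xi_j$ are distinct. By Proposition 4.1 and the uniqueness of (1.4), there are exactly $N$ nonzero profiles, and their transmission coefficients are the $B_j$. These profiles are therefore solitons. So $\delta(\tau_n,u_n)\to0$, a contradiction.

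**Step 2: local balance laws.** Choose measurably, from a countable dense set of parameters, a decomposition of $X_\tau$ that is within $\gamma$ of this infimum. Set $y_j=\gamma x_j$. By Step 1 and Lemmas 2.3 and 2.4, for $\operatorname{Im}z\ge\kappa_0$ and $\varphi\in C_c^\infty$,

$$F_\varphi(X_\tau)=-\sum_j\varphi(y_j)\log B_j-\mathcal C\big[\varphi\,\mathcal W[r]\big]+o(1),$$

$$(\gamma^{-1}\mathcal H+\mathcal N)F_\varphi(X_\tau)=-\sum_j\big[2\xi_j\varphi'(y_j)\log B_j+\varphi(y_j)\Gamma_j\big]-\mathcal C\big[2p\,\varphi'\,\mathcal W[r]\big]+o(1),$$

and $\sup_m(|V_mF_\varphi|+|Y_mF_\varphi|)=o(1)$. These errors are bounded and tend to zero in $\mathbb Q$-measure. In particular, the martingale in Proposition 3.3 tends to zero.

Take countable dense families of $\varphi$ and $z$. Any sequence of parameters satisfying (1.2) has a subsequence along which, almost surely:

- the convergence in Theorem 1.1 holds locally uniformly on $\mathbb C_+$;
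- the errors above tend to zero in $L^1(0,\tau_R)$;
- $\mathcal M$ and $\varepsilon$ tend to zero uniformly.

It suffices to prove the conclusion for such a realization, along the indices for which $\tau_R=T$.

**Step 3: the kinetic equation.** Along a further subsequence, the measures $d\tau\otimes\delta_{y_j(\tau)}$ and $d\tau\otimes\mathcal W[r]$ converge vaguely to measures $\pi_j$ and $\tilde f$. The second moment in $p$ of $\mathcal W[r]$ is bounded, so no mass escapes in $p$. Also $F_\varphi(X_0)\to-\varphi(0)\log\bar a_0$.

We pass to the limit in Proposition 3.3 and use $\Gamma_j=\partial_\tau\log B_j+\mathcal C[\Lambda_{\zeta_j(\tau)}]$. For real $\varphi\in C_c^\infty([0,T)\times\mathbb R)$ and $\operatorname{Im}z\ge\kappa_0$, we obtain

$$\sum_j\Big\{\varphi(0,0)\log B_{\zeta_j(0)}+\int(\partial_\tau+2\xi_j\partial_y)(\varphi\log B_j)\,d\pi_j\Big\}+\mathcal C[\Sigma]=0. \tag{6.1}$$

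Here $\Sigma$ is the finite real measure in $p$ given by

$$\Sigma=\varphi(0,0)\,\mu_0+\sum_j\int\varphi\,\Lambda_{\zeta_j(\tau)}\,d\pi_j+\int_{\tau,y}(\partial_\tau+2p\,\partial_y)\varphi\ d\tilde f .$$

The segments $S_j=\{\zeta_j(\tau):\tau\le T\}$ are disjoint, and their complement in $\mathbb C_+$ is connected. The real part of the left side of (6.1) is harmonic on this complement and locally integrable on $\mathbb C_+$. It therefore vanishes as a distribution on $\mathbb C_+$.

Take its Laplacian, using $\Delta\log|B_\zeta|=2\pi\delta_\zeta$. Test against a function equal to one near $S_j$ and to zero near the other segments. This gives

$$\varphi(0,0)+\int(\partial_\tau+2\xi_j\partial_y)\varphi\,d\pi_j=0 .$$

Hence $\pi_j=d\tau\otimes\delta_{2\xi_j\tau}$. The braces in (6.1) then vanish. So the Poisson integral of $\Sigma$ is zero, and $\Sigma=0$. This is the weak form of (1.7), and therefore $\tilde f=d\tau\otimes f_\tau$.

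**Step 4: all distances.** By Proposition 3.3, $\tau\mapsto F_\varphi(X_\tau)$ is uniformly within $o(1)$ of an equi-Lipschitz family. By Steps 2 and 3, it therefore converges uniformly on $[0,T]$ to

$$-\sum_j\varphi(2\xi_j\tau)\log B_j-\mathcal C[\varphi f_\tau].$$

Theorem 1.1 gives the same convergence for $\varphi\equiv1$.

Let $\tau_n\to\tau\in[\tau_0,T]$ be arbitrary, and take a profile decomposition of $u_n=X_{\tau_n}$. By Lemma 2.3, for $\operatorname{Im}z\ge\kappa_0$, the following complex measures in $y\in\mathbb R\cup\{\infty\}$ coincide:

$$\sum_l\log a(z;\phi^l)\,\delta_{y^l}+i\int\frac{f(\cdot,dp)}{p-z}=\sum_j\log B_j(z)\,\delta_{2\xi_j\tau}+i\int\frac{f_\tau(\cdot,dp)}{p-z}. \tag{6.2}$$

Since $\tau>0$, and since $\mu_0$ and $\Lambda$ have densities, the $y$-marginal of $f_\tau$ has no atom. Comparing the atoms at a point $y$, we find that

$$e^{\mathcal C[f(\{y\}\times\cdot)]}\prod_{l:\,y^l=y}a(\phi^l)$$

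equals $B_j$ if $y=2\xi_j\tau$, and equals $1$ otherwise.

By (1.4), there is exactly one nonzero profile at each point $2\xi_j\tau$, and there is none elsewhere. Its transmission coefficient is $B_j$, so it is a soliton with parameter $\zeta_j(\tau)$. Then (6.2) and Stieltjes inversion give $f=f_\tau$. Thus $\mathcal D(\tau_n,u_n)\to0$, which proves the uniform convergence.

If $X_0$ is a soliton, then $N=1$ and $f_0=0$, so the argument also covers $\tau=0$. ∎

## 7. Proof of technical lemmas

**Proof of Lemma 2.1.** Let the row vector $(\chi_0,\chi_1)$ solve

$$\chi_0'=-\chi_1u,\qquad \chi_1'=-iz\chi_1+\chi_0u^*,\qquad \chi(+\infty)=(1,0).$$

Then $Da[h]=\int\chi_1h\,\psi_0-\chi_0\,h^*\psi_1$.

Next, write $\varphi$ for $\varphi(\gamma x)$. Let the row vector $v$ be the solution, obtained by contraction as in (2.3), of

$$-v'=izv+\varphi u^*+(u^*w)v+(vw)u^* .$$

Differentiating (2.3) and integrating by parts gives $DF_\varphi[h]=\int\varphi\,h^*w+vh+(h^*w)(vw)$.

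The differential equations show that $\psi_1,\chi_1,w,v$ are bounded in $H^1$ when $u$ is bounded in $L^2$, and in $H^2$ when $u$ is bounded in $H^1$. The functions $\psi_0,\chi_0$ are bounded, with derivatives in $L^2$ and $H^1$ respectively. So $\nabla F$ is bounded in $H^1$ in the first case, and in $H^2$ in the second.

The $L^2$ bounds persist when $u$ and $u^*$ are treated as independent variables, and the dependence on them is holomorphic. By Cauchy's estimates, $\nabla F$ and its derivatives are bounded from $L^2$ to $H^1$. In particular,

$$|D^2F[h_1,h_2]|\le C\|h_1\|_{H^{-1}}\|h_2\|_2 ,$$

and $D^3F$ is bounded on $L^2$.

We now use $D(WF)[h]=D^2F[h,Wu]+DF[DW(u)h]$. Since $Wu\in L^2$ and $DW(u)$ maps $H^{-1}$ to $H^{-2}$, this expression is bounded for $h\in H^{-1}$. For $h\in L^2$ it is Lipschitz in $u\in L^2$. Indeed, $DW(u)$ maps $L^2$ to $H^{-1}$, and

$$\|Wu-W\tilde u\|_{H^{-1}}\le C\|u-\tilde u\|_2,\qquad \|(DW(u)-DW(\tilde u))h\|_1\le C\|u-\tilde u\|_2\|h\|_2 .$$

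The last assertion follows from $W'WF=D(WF)[W'u]$. ∎

**Proof of Lemma 2.2.** For $s>0$, put

$$k_{v,u}(s)=e^{-\kappa s}\int|v(y+s)||u(y)|\,dy .$$

Splitting $v$ and $u$, and using the Young and Hölder inequalities, gives

$$\|k_{v,u}\|_1\le\|v\|_*\|u\|_*,\qquad \|k_{v,u}\|_2\le\min\big(\|v\|_*\|u\|_2,\ \|v\|_2\|u\|_*\big).$$

Replace $u^*$ in (2.1) by an independent row vector $v$. As a function of $k$, the $n$th term is the Fourier transform of a function of $s=\sum_i(x_i-y_i)$. By symmetry in the $n$ pairs $(x_i,y_i)$, this function is bounded by $k_{v,u}^{*n}/n!$. So $a$ is entire in $(u,v)$, and $|a|\le\exp(\|v\|_*\|u\|_*)$.

For the first derivative in a direction $h$, drop the ordering constraints between the pair containing $h$ and the other pairs. Each of the $2n$ terms is then bounded by $k_{v,h}*k_{v,u}^{*(n-1)}/(n-1)!$, or by the same expression with $k_{h,u}$ in place of $k_{v,h}$. Plancherel's theorem gives $|\!|\!|Da[h]|\!|\!|_\kappa\le C(A)\|h\|_2$. Cauchy's estimates in the norm $\|\cdot\|_*$ give the remaining bounds. ∎

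**Proof of Lemma 2.3.** We recall a standard property of Husimi measures [14]. If $\varphi$ and $q$ are smooth and bounded together with their derivatives, then, uniformly on bounded subsets of $L^2$,

$$\int\varphi(\gamma x)\,r^*q(-i\partial_x)r\,dx=\int\varphi(y)q(p)\,d\mathcal W[r]+o(1). \tag{7.1}$$

Let $\tilde w=\sum_{l\le J}w(\phi^l)(\cdot-x_n^l)+K_zr_n^J$, and insert it in (2.3). Products of different profiles tend to zero. Products containing the remainder are $O(\|r_n^J\|_\infty)$ in $L^2$. By contraction,

$$\limsup_n\|w(u_n)-\tilde w\|_2\le C\limsup_n\|r_n^J\|_\infty .$$

We substitute $\tilde w$ for $w$ in $F_\varphi$. The cross terms vanish in the limit, because $r_n^J(\cdot+x_n^l)\rightharpoonup0$ in $H^1$. We apply (7.1) to the symbol $1/(i(p-z))$ of $K_z$. Letting $n\to\infty$ and then $J\to\infty$ proves the first assertion for $\nu=0$.

The flux is treated in the same way. For a soliton, (2.6) gives $J=2\xi\,u^*w$. For the remainder, the symbol is

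$$\frac{z+p}{i(p-z)}-i=\frac{2p}{i(p-z)} .$$

The sequence $e^{\theta W}u_n$ has the profiles $e^{\theta W}\phi^l$, with the same $y^l$ and the same $f$. Indeed, $e^{\theta V_m}$ translates the components of the remainder by bounded amounts, while $e^{\theta Y_m}$ changes the remainder by $O(\|r_n^J\|_\infty)+o(1)$ in $L^2$. So $F_\varphi(e^{\theta W}u_n)$ converges for every $\theta$. By Lemma 2.1, its second derivative in $\theta$ is equi-Lipschitz for $|\theta|\le1$. Hence it converges in $C^2$.

Lemma 2.2, (2.7) and $Da(0)=0$ give

$$|a(\phi)-1|+|Wa(\phi)|+|W^2a(\phi)|\le C\|\phi\|_{H^1}^2$$

on bounded sets, locally uniformly in $z$. This justifies termwise differentiation. Taking $\varphi\equiv1$ proves the assertion on $a$ for $\kappa\ge\kappa_0$. Vitali's theorem extends it to $\mathbb C_+$. ∎

**Proof of Lemma 2.4.** Under the scaling $u\mapsto\eta u(\eta\cdot)$, the fields $V_m$ and $Y_m$ are multiplied by $\eta$ and $\eta^2$. Together with the other symmetries, this reduces the proof to $u=Q\mathbf e_1$, where $Q=\operatorname{sech}$ and $\mathbf e_1,\mathbf e_2$ is the canonical basis. In this case

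$$\psi_0=\frac{z-i\tanh x}{z+i},\qquad \psi_1=\frac{iQ}{z+i}\,\mathbf e_1,\qquad a=B_i .$$

Let $u_\theta=e^{\theta W}u$, which is a smooth curve of Schwartz functions. For such potentials, (1.3) also makes sense for real $z=p$. The coefficient $b(p)=\lim_{x\to+\infty}e^{-ipx}\psi_1$ is a Schwartz function depending smoothly on the potential, and $|a|^2+|b|^2=1$ on $\mathbb R$ (see [1]). Note that $b=0$ for $\theta=0$.

For small $\theta$, the function $a(u_\theta)$ is uniformly close to $B_i$ on the closed half-plane. So it has a single zero $\xi_\theta+i\eta_\theta$, and its measure is

$$\mu^\theta=-\frac1{2\pi}\log(1-|b|^2)\,dp=\Big(\frac{\theta^2}{2\pi}|\dot b|^2+O(\theta^3)\Big)dp,\qquad \dot b=\partial_\theta b|_{\theta=0}.$$

By (2.4) and the conservation of $M$ and $P$,

$$2\eta_\theta+\int d\mu^\theta=2,\qquad 2\eta_\theta\xi_\theta+\int p\,d\mu^\theta=0 .$$

We will see that $|\dot b|^2$ is even in $p$, so $\xi_\theta=O(\theta^3)$. Therefore $Wa=0$ and

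$$\frac{W^2a}{a}=-\frac12\Big(\int\Lambda^W\Big)\,\partial_\eta\log B_\zeta\big|_{\zeta=i}+\mathcal C[\Lambda^W],\qquad \Lambda^W=\frac{|\dot b|^2}\pi. \tag{7.2}$$

If $Wu=h_1\mathbf e_1+h_2\mathbf e_2$, variation of constants in (1.3) gives

$$|\dot b_1|=\frac1{1+p^2}\Big|\int e^{-ipx}\big(h_1(p-i\tanh x)^2-\bar h_1Q^2\big)dx\Big|,$$

$$|\dot b_2|=\frac1{\sqrt{1+p^2}}\Big|\int e^{-ipx}h_2\,(p-i\tanh x)\,dx\Big| .$$

In our two cases,

$$V_mu=-Q'\big(m_3\mathbf e_1+(m_1+im_2)\mathbf e_2\big),\qquad Y_mu=\tfrac{3i}8Q^3\big((m_3^2-\tfrac13)\mathbf e_1+m_3(m_1+im_2)\mathbf e_2\big).$$

We use the Fourier transforms

$$\hat Q=\pi\operatorname{sech}\frac{\pi p}2,\qquad \widehat{Q^3}=\frac{1+p^2}2\,\hat Q,\qquad \widehat{Q^5}=\frac{9+p^2}{12}\,\widehat{Q^3},\qquad \widehat{Q^n\tanh}=-\frac{ip}n\,\widehat{Q^n}.$$

They give

$$|\dot b|^2=\tfrac14(1-m_3^2)(1+p^2)\,\hat Q^2\qquad\text{for }W=V_m,$$

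$$|\dot b|^2=\tfrac9{64}\Big[\tfrac1{16}(m_3^2-\tfrac13)^2(1+p^2)+\tfrac19m_3^2(1-m_3^2)\,p^2\Big](1+p^2)\,\hat Q^2\qquad\text{for }W=Y_m .$$

The spherical averages of $1-m_3^2$, $(m_3^2-\frac13)^2$ and $m_3^2(1-m_3^2)$ are $\frac23$, $\frac4{45}$ and $\frac2{15}$. Hence

$$\alpha\,\mathbb E_m\Lambda^{V_m}+\tfrac{1-\alpha}3\,\mathbb E_m\Lambda^{Y_m}=\Lambda_i ,$$

with $\Lambda_i$ as in (1.6). Finally, $\frac1{2\pi}\int p^{2n}\hat Q^2\,dp$ equals $2$, $\frac23$, $\frac{14}{15}$ for $n=0,1,2$. This gives $\frac12\int\Lambda_i=\frac{4\alpha}9+\frac{1-\alpha}{450}=g(1)$, and (7.2) yields the lemma. ∎

**Proof of Lemma 2.5.** Let $\lambda=M(\phi)/2$ and $S(x)=\int_{-\infty}^x|\phi|^2-\lambda$. Set $h=\phi'+S\phi$. Expanding the square gives the classical identity

$$\|h\|_2^2=H(\phi)+\tfrac23\lambda^3 .$$

Since $\|S\phi\|_2^2=\frac23\lambda^3$, part (1) follows.

In case (2), $\|h\|_2\le C\sqrt\delta$. Translate so that $S(0)=0$. We have $(S'+S^2)'=2\operatorname{Re}\phi^*h$. Hence $S'=\lambda^2-S^2+\epsilon$, where $\|\epsilon\|_\infty\le C\sqrt\delta$.

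Let $S_0=\lambda\tanh\lambda x$. The difference $D=S-S_0$ satisfies

$$D'=-(S+S_0)D+\epsilon,\qquad D(0)=0 .$$

Since $S$ has the sign of $x$, this gives $\|D\|_\infty\le\|\epsilon\|_\infty/\lambda$. Therefore $\phi'+S_0\phi=h-D\phi$ is $O(\sqrt\delta)$ in $L^2$, and

$$\phi(x)=\phi(0)\operatorname{sech}\lambda x+\int_0^x\frac{\cosh\lambda y}{\cosh\lambda x}\,(h-D\phi)(y)\,dy .$$

The kernel is at most $2e^{-\lambda|x-y|}$, so the integral is $O(\sqrt\delta)$ in $H^1$. Comparing masses gives $|\phi(0)|=\lambda+O(\sqrt\delta)$. Since $|\lambda-\eta|\le\delta$, part (2) follows. ∎

**Admissible data are open and dense in $L^1\cap H^1$.** For $u\in L^1$, the series (2.1) shows that $a$ is continuous on the closed half-plane and tends to 1 at infinity. It also shows that $a$ depends continuously on $u\in L^1$ in the uniform norm. So $u\in L^1\cap H^1$ is admissible exactly when $a$ has no real zero and its zeros are simple with distinct real parts. This condition is open.

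For density, take $u\in C_c^\infty$ supported to the left of some point $x_0$. Then $a$ is entire, with finitely many zeros in the closed half-plane. For $h\in C_c^\infty$ supported to the right of $x_0$,

$$a(z;u+\epsilon h)=a(z;u)-\epsilon\Big(\int h^*(x)e^{iz(x-x_0)}dx\Big)\psi_1(x_0;z)+O(\epsilon^2).$$

At a zero of $a$ we have $\psi_1(x_0;z)\ne0$. Distinct exponentials are linearly independent, so the first order term can be prescribed arbitrarily at these zeros. One small perturbation makes them simple. A second one moves them off the real axis and separates their real parts. ∎
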